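\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,booktabs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Prep}{\textsf{Prepare}}
\newcommand{\Comp}{\textsf{Complete}}
\newcommand{\eps}{\varepsilon}
\setlist{itemsep=0.2em,topsep=0.35em}

\title{Online Survivable Network Design with Exact Connectivity\\ and a Subpolynomial Competitive Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online survivable network design, requests $(s,t,k)$ arrive in a known
graph with $n$ vertices and $m$ priced edges. Each request must at once
receive $k$ edge-disjoint $s$--$t$ paths among the edges bought so far. The
best known competitive ratio, $O(k\log^3 n)$, is due to Gupta,
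Krishnaswamy, and Ravi~\cite{GKR12}. For the general problem, the factor
$k$ has so far been avoided only by providing fewer paths than requested.

We show that there is a randomized algorithm that provides all requested
paths and has competitive ratio $2^{O(\sqrt{\log m\log\log m})}=m^{o(1)}$,
for arbitrary pairs and arbitrary requirements. This algorithm is not
computationally efficient. When requests arrive in random order, we obtain
a polylogarithmic ratio in polynomial time, again with no dependence on
$k$. The same holds for the two-stage stochastic version of the problem.
\end{abstract}

\section{Introduction}

A network is survivable if its important vertex pairs stay connected when
some edges fail. In survivable network design, each pair specifies how many
edge-disjoint paths it needs, and we look for a cheapest subgraph of a given
graph that has all these paths. When the pairs are known, the iterative
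rounding algorithm of Jain~\cite{Jain01} is within a factor two of optimal,
however large the requirements are.

This paper concerns the online problem, in which the pairs are revealed one
by one and a bought edge is never returned. With unit requirements, the
optimal competitive ratio is $\Theta(\log n)$~\cite{IW91,BC97}. For
requirements up to $k$, Gupta, Krishnaswamy, and Ravi~\cite{GKR12} achieve
$O(k\log^3n)$, and this bound has not been improved for general $k$.
Progress has come from weakening the goal. Dehghani et al.~\cite{DEHLS18}
obtain polylogarithmic ratios by providing about half of the requested
paths. Hajiaghayi and Seddighin~\cite{HS26} need to give up only an
$\eps$ fraction of them, at a price proportional to $1/\eps$.

Does insisting on the last few paths force a polynomial competitive ratio?
For $k=n^{\Omega(1)}$, every ratio between logarithmic and polynomial has
been consistent with what is known. We show that the answer is no.
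\begin{itemize}
\item For every oblivious request sequence, exact connectivity can be
provided with competitive ratio $2^{O(\sqrt{\log m\log\log m})}$. On simple
graphs this is $n^{o(1)}$ for every $k$.
\item For requests in random order, a polynomial-time algorithm provides
exact connectivity with a polylogarithmic competitive ratio.
\item Two-stage stochastic survivable network design has a polynomial-time
polylogarithmic approximation, for an arbitrary scenario distribution given
by samples.
\end{itemize}
All three results allow arbitrary pairs and nonuniform requirements.

The first result does not reach the polylogarithmic ratio asked for
in~\cite{HS26}. It improves on~\cite{GKR12} once $k$ exceeds
$2^{c\sqrt{\log m\log\log m}}$ for a constant $c$. Its proof ends with the
minimax theorem and gives no polynomial running time.
Table~\ref{tab:results} compares the bounds, and
Section~\ref{sec:approach} states them formally.

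\begin{table}[t]
\centering\small
\begin{tabular}{@{}lllll@{}}
\toprule
Result & Arrivals & Loss & Competitive ratio & Polynomial time\\
\midrule
\cite{GKR12} & Oblivious & None & $O(k\log^3n)$ & For fixed $k$\\
\cite{HS26} & Oblivious & $1+\eps$ & $O(\eps^{-1}\log n\log^2m)$ & Yes\\
This paper & Oblivious & None & $2^{O(\sqrt{\log m\log\log m})}$ & No\\
This paper & Random order & None & $O(\log^{17}(mh))$ & Yes\\
\bottomrule
\end{tabular}
\caption{Randomized algorithms for arbitrary pairs and requirements. Here
$k$ is the largest requirement and $h$ is the number of requests. An
algorithm with loss $1+\eps$ may divide each requirement by $1+\eps$.}
\label{tab:results}
\end{table}

\subsection{Related work}

Much better ratios than ours are known in special cases. When a globally
$k$-edge-connected graph is free and every request asks for one more path,
the optimal ratio is logarithmic. This is shown by Naor, Umboh, and
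Williamson~\cite{NUW22} for trees, by Garg and Subramanian~\cite{GS26} for
unit costs, and by Garg, Hommelsheim, and Lindermayr~\cite{GHL26} in
general. Dehghani et al.~\cite{DEHLS18} give constant and logarithmic
ratios for single-source requests drawn from distributions. On the negative
side, online directed Steiner network~\cite{HLMT26} and online
vertex-connectivity augmentation~\cite{LMT26} have lower bounds of
$2^{\Omega(\sqrt{\log n})}$, even with unlimited computation. For edge
connectivity, the best lower bound is $\Omega(\log n)$.

Buying a network for sampled requests and then augmenting it is the method
of Gupta, Kumar, P\'al, and Roughgarden~\cite{GKPR07} and of Gupta, P\'al,
Ravi, and Sinha~\cite{GPRS11}. Their analyses use strict cost shares, and
our main technical theorem plays the same role. Our recursion, which loses
a factor at every level, resembles the multistage sampling
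of~\cite{GPRS11}. Gupta and Kumar~\cite{GK09} give a constant approximation
for two-stage Steiner forest. For higher connectivity and general costs,
\cite{GKR12} treats the two-stage problem with independent arrivals, with a
ratio that grows with $k$.

Several other ingredients are borrowed. Treating the most deficient cuts
first goes back to Goemans et al.~\cite{GGPSTW94}. Chuzhoy and
Khanna~\cite{CK08} bound the average cost of connecting a terminal to the
other terminals. Disjoint isolating cuts are used by Li and
Panigrahi~\cite{LP20}, among others. Our random split of a sample is the
symmetrization of Vapnik and Chervonenkis~\cite{VC71}, and our spanning
forest step follows the sampling idea of Karger, Klein, and
Tarjan~\cite{KKT95}. The new parts are the exchange between private guards
and common hubs, and the analysis of chains of nearly tight cuts.

\subsection{Preliminaries}

\paragraph{Graphs and cuts.}
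Throughout, $G=(V,E)$ is a connected undirected multigraph with $n$
vertices, $m\ge4$ edges, and nonnegative rational costs $c$. An edge can be
bought once and has capacity one. For $F\subseteq E$ and $S\subseteq V$, let
$d_F(S)$ be the number of edges of $F$ with exactly one endpoint in $S$, and
let $F[S]$ be the set of those with both. We use submodularity and
posimodularity:
\begin{align*}
d_F(S)+d_F(S')&\ge d_F(S\cap S')+d_F(S\cup S'),\\
d_F(S)+d_F(S')&\ge d_F(S\setminus S')+d_F(S'\setminus S).
\end{align*}
A set \emph{separates} two vertices if it contains exactly one of them. Let
$\lambda_F(u,v)$ be the minimum of $d_F$ over such sets, with
$\lambda_F(u,u)=\infty$. Then
$\lambda_F(u,w)\ge\min\{\lambda_F(u,v),\lambda_F(v,w)\}$.

\paragraph{Requests and benchmarks.}
A request is a triple $(s,t,k)$ with $s\ne t$ and an integer
$1\le k\le\lambda_E(s,t)$. A set $F$ \emph{serves} it if
$\lambda_F(s,t)\ge k$. A \emph{batch} $B$ is a possibly empty set of
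requests, and $\OPT(B)$ is the least cost of serving all of them. An online
algorithm must serve each request on arrival, on every execution. It is
$\gamma$-competitive if its expected cost is at most $\gamma\,\OPT$ on every
sequence that is fixed independently of its coins. The \emph{cut LP} of $B$
minimizes the cost of $\xi\in[0,1]^E$, subject to $\xi$ having mass at least
$k$ across every set that separates a request $(s,t,k)\in B$.

\paragraph{Classical tools.}
We use three results as stated here.
\begin{itemize}
\item \emph{Jain's algorithm}~\cite{Jain01} serves a batch in polynomial
time, at a cost of at most twice the value of its cut LP.
\item Every $F\subseteq E$ has a \emph{Gomory--Hu tree}~\cite{GH61},
computable in polynomial time. This is a weighted tree on $V$ in which
$\lambda_F(u,v)$ is the least weight on the $u$--$v$ path. Deleting a tree
edge leaves two sides, and the weight of the edge equals $d_F$ of either
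side.
\item The \emph{Lov\'asz--Cherkassky theorem}~\cite{Lov76,Che77} concerns
disjoint nonempty vertex sets $T_1,T_2,\ldots$ and $F\subseteq E$. There is a
fractional packing of paths of $F$, each joining two different sets, with
load at most one on each edge and the following property. For every $j$, the
paths with an end in $T_j$ have total weight equal to the minimum cut
between $T_j$ and the union of the other sets.
\end{itemize}

\section{Our Results and Techniques}
\label{sec:approach}

\subsection{Our results}

\begin{theorem}[Oblivious arrivals]
\label{thm:adv}
Online survivable network design, with arbitrary pairs and requirements,
has a randomized algorithm with competitive ratio
$2^{O(\sqrt{\log m\log\log m})}$.
\end{theorem}

\begin{theorem}[Random order]
\label{thm:random}
There is a randomized polynomial-time online algorithm whose expected cost
is $O(\log^{17}(mh))\,\OPT$ on any $h$ requests that arrive in uniformly
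random order. It does not need to know $h$.
\end{theorem}

In the two-stage problem, we first buy edges at cost $c$. A batch is then
drawn from a distribution, and we must finish serving it at cost $\sigma c$,
where $\sigma\ge1$ is given. The objective is the expected total cost.

\begin{theorem}[Two stages]
\label{thm:two}
Given sample access to the distribution, the two-stage problem has a
randomized $O(\log^{16}(m\sigma))$-approximation, in time polynomial in the
input size and $\sigma$.
\end{theorem}

All three follow from one statement. Having seen all but one of $M$
batches, we can buy a cheap network that leaves the missing batch with
little more than its proportional share of the optimum. A random sequence
is \emph{exchangeable} if permuting it does not change its distribution.

\begin{theorem}[Leaving one batch out]
\label{thm:loo}
There are randomized polynomial-time algorithms \Prep{} and \Comp{} as
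follows. Given batches $B_1,\ldots,B_{M-1}$, \Prep{} outputs $Z\subseteq E$.
Given the run of \Prep{} and any batch $B$, \Comp{} outputs $Y(B)$ such that
$Z\cup Y(B)$ serves $B$. If $B_1,\ldots,B_M$ is exchangeable and
$C=\OPT(B_1\cup\cdots\cup B_M)$, then
\[
\E[c(Z)]\le\alpha\,\E[C],\qquad
\E[c(Y(B_M))]\le\frac{\alpha}{M}\,\E[C],\qquad
\alpha=O(\log^{16}(mM)).
\]
\end{theorem}

We have not tried to optimize the exponents.

\subsection{Guards and hubs}

We raise connectivity in polylogarithmically many layers. A layer starts
with every request at most $\Delta$ paths short, and it gains $\eps$ paths,
where $\Delta/\eps$ is polylogarithmic. Within a layer, only cuts that are
nearly minimum for some request matter. Such cuts can be uncrossed with an
additive error of $O(\eps)$, whatever the value of $k$.

Each batch keeps a set of \emph{guards}, vertices that meet both sides of all
its nearly minimum cuts. Initially every vertex is a guard, and a batch
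with no guards has finished the layer. To reduce their number, we pool the
guards of $r$ sampled batches into a set $N$ of \emph{hubs}. A new batch can
cheaply cover all its nearly minimum cuts that avoid $N$. Consequently, a
much larger sample of $R\gg r$ batches is guarded by only $|N|$ vertices. We
then convert this back into about $|N|/R$ guards per batch, up to
logarithmic factors.

\subsection{Chains}

Few hubs force most of the relevant cuts in a Gomory--Hu tree to lie in
long nested chains, with no hub between the first and last cut. Picture many
requests placed along a ring, each needing some paths that go all the way
around. One expensive purchase may serve all of them, or each may have a
cheap local alternative. Edges bought independently at random need not help
in this situation; compare~\cite[Appendix B]{HS26}.

We instead buy an offline solution $H$ for half of a sample. Suppose that two
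cuts of a chain from the other half remain nearly tight. Then the requests
that $H$ serves between these cuts are helped, locally, by the part of $H$
between the cuts. Such parts are cheap on average. We show that lying between
the two cuts is certified by two requests and one vertex, without reference
to $H$. There are only polynomially many certificates, so a union bound shows
that unserved requests between the cuts are just as cheap.

\subsection{From exchangeable to arbitrary sequences}

By the minimax theorem, we may assume that the request sequence comes from a
known distribution. We divide it into $b$ blocks. Before each block, we
sample $b-1$ possible versions of it and apply Theorem~\ref{thm:loo}. This
costs $b$ times a polylogarithmic factor times the optimum. It leaves $b$
shorter instances whose optima sum to a polylogarithmic factor times the
original one. Recursing and balancing $b$ against the depth gives
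Theorem~\ref{thm:adv}.

\section{Records, Layers, and Tasks}
\label{sec:frame}

Sections~\ref{sec:frame}--\ref{sec:param} prove Theorem~\ref{thm:loo}. We
condition on the multiset of batches, so $C$ is fixed and their order is
uniformly random. Let $\ell=\lceil\log_2(2mM)\rceil$, so that $nM\le2^\ell$.

\paragraph{Steps and records.}
\Prep{} performs a sequence of \emph{steps}. A step consumes a new
\emph{group} of input batches, enlarges $Z$, and fixes a rule for updating
the \emph{record} of an arbitrary batch $B$. The record contains $B$, a
growing set $Y(B)$ of edges, and further data described below. Both $Z$ and
$Y(B)$ start empty. The \emph{base} of $B$ is $Z\cup Y(B)$.

A batch that has not been consumed is \emph{fresh}. Its record is obtained by
applying all rules so far, using its own coins. \Comp{} applies all rules to
its argument. Thus $B_M$ is always fresh, and the records of the fresh
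batches are exchangeable given the earlier steps.

Every step begins by adding to $Z$ the current set $Y(B')$ of each $B'$ in
its group. After this, the base of any fresh batch $B$ is the union of the
previous bases of $B$ and the group. To update $B$, we insert it at a
uniformly random position of the group, or of a designated part of the
group. We run a procedure that does not know this position, and we keep only
its output for $B$. By exchangeability, the expectation of an output for $B$
equals the expected average over the positions that $B$ could occupy. We
refer to this as \emph{averaging}.

\paragraph{Layers.}
A layer has a real parameter $\Delta\ge1$. At its start, the base of each
fresh batch gives every request $(s,t,k)$ of that batch connectivity at least
$k-\Delta$. At its end, the bound is $k-\Delta+\eps$. A layer has $\Pi$
\emph{phases}, each consisting of one \emph{hub step} and $\rho$
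\emph{rounds}, where
\begin{equation}
\Pi=\ell+1,\qquad \rho=2\ell+3,\qquad g=\frac{\Delta}{4\Pi},\qquad
\eps=\frac{g}{3\rho}.
\label{eq:par}
\end{equation}
We maintain a \emph{margin} $L$, initially $\Delta$. A hub step lowers it by
$g$ and a round by $3\eps$. Hence $\Delta\ge L\ge\Delta/2\ge4\eps$ throughout.

\paragraph{Tasks.}
Within a layer, a record holds a list of \emph{tasks} $(z,w,a)$, each with
two endpoints and a real \emph{floor} $a$. Initially these are
$(s,t,k-\Delta)$ for the requests of the batch. The \emph{slack} in an edge
set $F$ of a set $S$ separating $z$ and $w$ is $d_F(S)-a$. The task is
\emph{done} in $F$ if $\lambda_F(z,w)\ge a+\eps$. We maintain three
invariants for each fresh batch $B$.
\begin{enumerate}[label=(I\arabic*)]
\item Every set that separates a task has nonnegative slack in the base.
\item If $H$ serves $B$, every set that separates a task has slack at least
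$L$ in the union of $H$ and the base.
\item In any superset of the base in which all tasks are done, every request
$(s,t,k)\in B$ has connectivity at least $k-\Delta+\eps$.
\end{enumerate}
They hold initially. A vertex set \emph{guards} a task if it meets every
separating set whose slack in the base is less than $L$. Guarding and the
invariants survive enlarging the base, lowering the margin, and deleting a
task that is done in the base.

An \emph{end} is a task $(z,w,a)$ with its endpoints ordered, so each task
has two ends. We call $z$ the \emph{vertex} of the end. A \emph{shore} of the
end is a set that contains $z$ and not $w$.

At the start of a phase, the record includes a set $U(B)$ that guards all its
tasks. In the first phase, $U(B)=V$. Among tasks with the same endpoints we
keep only one of highest floor, so a phase starts with at most $n^2$ tasks
per batch.

\section{From Private Guards to Common Hubs}
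\label{sec:hubs}

We first record a consequence of the Lov\'asz--Cherkassky theorem.

\begin{lemma}[Isolation]
\label{lem:iso}
Given $F\subseteq E$, nonnegative costs, and disjoint nonempty vertex sets
$T_j$, we can find in polynomial time sets $F_j\subseteq F$ whose costs sum
to at most three times the cost of $F$, with the following property. If $S$
avoids $T_i$ for all $i\ne j$, then $d_{F_j}(S)\ge d_F(S')$ for some $S'$ with
$S\cap T_j\subseteq S'\subseteq S$.
\end{lemma}

\begin{proof}
Let $C_j$ be an inclusion-minimal minimizer of $d_F$ among the sets that
contain $T_j$ and avoid every other $T_i$. By posimodularity, the $C_j$ are
disjoint. Let $P_j$ be a cheapest union of $d_F(C_j)$ edge-disjoint paths of
$F$ from $T_j$ to the other sets. By integrality of flows, $P_j$ costs no
more than the paths with an end in $T_j$ in a Lov\'asz--Cherkassky packing.
Each such path has two ends. So the sets $F_j=P_j\cup F[C_j]$ satisfy the
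cost bound.

The set $F_j$ contains every edge of $F$ that touches $C_j$. Every path of
$P_j$ leaves $S\cup C_j$, so $d_{F_j}(S\cup C_j)\ge d_{F_j}(C_j)$.
Submodularity gives $d_{F_j}(S)\ge d_{F_j}(S\cap C_j)=d_F(S\cap C_j)$.
\end{proof}

\begin{lemma}[Hub step]
\label{lem:hub}
Consume a group of $r-1$ batches, and let $N$ be the union of their sets $U$.
There is an update after which $N$ guards all tasks of every fresh batch $B$,
with margin $L-g$. It increases $\E[c(Y(B))]$ by $O(\ell^5)\,C/r$.
\end{lemma}

\begin{proof}
Number the group together with $B$ as $1,\ldots,r$, with guard sets
$U_1,\ldots,U_r$. Let $\Gamma$ be the union of their bases and write
$d=d_\Gamma$. Delete the tasks that are done in $\Gamma$. Call a shore of an
end of batch $j$ \emph{dangerous} if its slack in $\Gamma$ is less than $L-g$
and it avoids $U_i$ for all $i\ne j$. Let $X_j$ be the set of vertices of the
ends of batch $j$ that have a dangerous shore. It can be found by minimum-cut
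computations. It suffices to raise the slack of all dangerous shores to $L$.

\emph{Claim 1. Let $S$ be a dangerous shore of an end $(z,w,a)$ of batch $j$.
If $S$ contains an endpoint of a task $(z',w',a')$ of a batch $i\ne j$, then
$a>a'$.}

Suppose first that $S$ contains both $z'$ and $w'$. Their task is not done, so
some set $A$ separates them with slack less than $\eps$. By complementing,
assume $w\notin A$. Then $d(S\cup A)\ge a$ by (I1). The set $S\cap A$
separates $z'$ and $w'$ and avoids $U_i$, so $d(S\cap A)\ge a'+L$.
Submodularity gives $L<(L-g)+\eps$, which is false. Hence $S$ itself
separates $z'$ and $w'$. Since it avoids $U_i$, we get
$a'+L\le d(S)<a+L-g$.

\emph{Claim 2. A dangerous shore $S$ of batch $j$ meets $X_i$ for fewer than
$4\Pi$ indices $i\ne j$.}

Let $(z,w,a)$ be the end of $S$. For each such $i$, choose an end
$(z_i,w_i,a_i)$ of batch $i$ with $z_i\in S$, and a dangerous shore $S_i$ of
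it. Claim 1 gives $a>a_i$. Applied to $S_i$, it then shows that $w\notin S_i$.
Start with $W=S$ and add the sets $S_i$ one at a time. Just before $S_i$ is
added, $W$ avoids $U_i$. So $W\cap S_i$ is a shore of $(z_i,w_i,a_i)$ with
slack at least $L$, and submodularity gives $d(W\cup S_i)\le d(W)-g$. The
final set is still a shore of $(z,w,a)$ and has nonnegative slack. Therefore
fewer than $L/g\le4\Pi$ sets were added.

We can now describe the update. Consider all residue classes
$A\subseteq\{1,\ldots,r\}$ modulo each of the first $4\Pi\ell+1$ primes. There
are $O(\ell^5)$ classes. A nonzero difference of two indices has at most
$\ell$ prime factors. So, for any $j$ and any set of fewer than $4\Pi$ other
indices, some class contains $j$ and none of the others.

Let $H$ be Jain's solution for the $r$ batches. Let $F=\Gamma\cup H$, with the
edges of $\Gamma$ free, so that $F$ costs at most $2C$. For each class $A$,
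apply Lemma~\ref{lem:iso} to $F$ and the nonempty sets among the following:
the sets $T_j=X_j\setminus\bigcup_{i\in A\setminus\{j\}}X_i$ for $j\in A$, and
the set $T_0$ of vertices that lie in two or more $X_i$ with $i\in A$. Batch
$j$ adds $F_j\setminus\Gamma$ to its set $Y$. Averaging gives the cost bound.

Finally, let $S$ be a dangerous shore of an end $(z,w,a)$ of batch $j$. By
Claim 2, there is a class $A\ni j$ such that $S$ avoids $X_i$ for all other
$i\in A$. For this class, $z\in T_j$, and $S$ avoids $T_0$ and the other
$T_i$. The set $S'$ of Lemma~\ref{lem:iso} is a shore of the same end. By
(I2), $d_{F_j}(S)\ge d_F(S')\ge a+L$.
\end{proof}

After the hub step, we declare all tasks \emph{open} and reset $U(B)$ to be
empty. The rounds will create \emph{parked} tasks. From now on, $N$ guards the
open tasks and $U(B)$ guards the parked ones.

\section{Chains of Nearly Tight Cuts}
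\label{sec:chains}

This section is deterministic. Fix a vertex set $N$ and edge sets $\Gamma$ and
$\Gamma^+=\Gamma\cup H$. We write $d=d_\Gamma$, and slack refers to $\Gamma$
unless we say otherwise. For every task considered here, we assume that all
separating sets have nonnegative slack, and that those avoiding $N$ have
slack at least $L$.

A \emph{chain} is a sequence of ends $e_i=(z_i,w_i,a_i)$ with shores
$S_1\subset S_2\subset\cdots$ such that
\begin{itemize}
\item each $S_i$ has slack less than $\eps$ in $\Gamma^+$, and hence in
$\Gamma$;
\item all $S_i$ have the same intersection with $N$; and
\item $z_i\notin S_{i-1}$ for $i\ge2$.
\end{itemize}
The \emph{region} of the chain is its last shore minus its first.

\subsection{Finding chains}

An end $(z,w,a)$ \emph{sees} another end with vertex $z'$ if
$\lambda_{\Gamma^+}(z,z')\ge a+\eps$.

\begin{lemma}[Decomposition]
\label{lem:decomp}
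Consider a set of ends whose tasks are not done in $\Gamma^+$, none of which
sees another. In polynomial time, it can be partitioned into at most $4|N|$
chains so that each vertex lies in at most two regions.
\end{lemma}

\begin{proof}
Take a Gomory--Hu tree of $\Gamma^+$. For an end $e=(z,w,a)$, let $f_e$ be the
first edge of weight less than $a+\eps$ on the tree path from $z$ to $w$. Let
$S_e$ be the side of $f_e$ that contains $z$.

Suppose that another end $e'=(z',w',a')$ has $z\in S_{e'}\subseteq S_e$. Let
$u$ be the endpoint of $f_{e'}$ in $S_{e'}$. The path from $z$ to $w$ reaches
$u$ before it traverses $f_e$, so $\lambda_{\Gamma^+}(z,u)\ge a+\eps$. Likewise
$\lambda_{\Gamma^+}(z',u)\ge a'+\eps$. Then the end of smaller floor sees the
other, a contradiction.

Group the ends by their \emph{trace} $S_e\cap N$. Both $S_e$ and its complement
separate $z$ and $w$ with slack less than $L$, so each trace is a nonempty
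proper subset of $N$. Two sides of tree edges with the same such trace
intersect, and so do their complements. They are therefore nested. By the
previous paragraph, each group is a chain. The traces that avoid a fixed
vertex of $N$, together with the complements of the other traces, form a
laminar family. Hence there are at most $4|N|$ traces.

If $v$ lies in the region of a chain with trace $X$, then both $X$ and
$N\setminus X$ are traces of sides that avoid $v$. These sides form a laminar
family, and so do their traces. A laminar family on $N$ contains at most one
pair of nonempty complementary sets. This leaves two choices for $X$.
\end{proof}

\subsection{All nearly tight shores respect the order of a chain}

The shores of a chain depend on $H$. The next lemma shows that other nearly
tight shores order the ends in the same way.

\begin{lemma}[Order]
\label{lem:order}
The following hold in every chain.
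\begin{enumerate}[label=(\alph*)]
\item A shore of $e_i$ with slack at most $L-2\eps$ contains $z_j$ for all
$j\le i$.
\item Let $S$ be a shore of $e_i$ with slack at most $L-3\eps$, and let $j>i$.
If $w_j\in S$, then $w_i\notin S_j$ and $z_1,\ldots,z_j\in S$.
\item Let $j>i$ and $w_i\notin S_j$. Every set $S$ that contains $z_j$ but
neither $z_i$ nor $w_i$ has $d(S)\ge a_i+L-3\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $S$ is a shore of $e_i$, then so are $S\cap S_i$ and $S\cup S_i$. By
submodularity, the slack of each exceeds that of $S$ by less than $\eps$.

(a) Let $S$ be the shore and $S'=S\cap S_i$. Suppose that $z_j\notin S$ for
some $j<i$. Then $S_j\setminus S'$ is a shore of $e_j$, and $S'\setminus S_j$ is
a shore of $e_i$ that avoids $N$. Posimodularity gives the contradiction
\[
a_j+(a_i+L)\le d(S_j)+d(S')<(a_j+\eps)+(a_i+L-\eps).
\]

(b) Let $S'=S\cup S_i$ and $D=S_j\setminus S'$. The set $D$ avoids $N$, $z_i$,
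and $w_j$. The set $S'\setminus S_j$ contains $w_j$ and not $z_j$, so
$d(S'\setminus S_j)\ge a_j$. By posimodularity,
\[
d(D)\le d(S')+d(S_j)-a_j<a_i+L-\eps.
\]
Thus $D$ does not separate $z_i$ and $w_i$. So $w_i\notin D$, which means
$w_i\notin S_j$. Now $S_j$ is a shore of $e_i$, so $a_i<a_j+\eps$ and
$d(D)<a_j+L$. Hence $D$ does not separate $z_j$ and $w_j$ either. So
$z_j\notin D$, and since $z_j\notin S_i$, we get $z_j\in S$. Finally,
$S\cup S_j$ is a shore of $e_i$. By submodularity, $S\cap S_j$ is then a shore of
$e_j$ with slack less than $L-2\eps$, and (a) applies to it.

(c) Suppose that $d(S)<a_i+L-3\eps$. The set $S\cup S_j$ is a shore of $e_i$, so
$S\cap S_j$ is a shore of $e_j$ with slack less than $L-2\eps$. By (a) it
contains $z_i$, a contradiction.
\end{proof}

For $x<i<y$, define the \emph{piece} of $e_i$ in the interval $(x,y)$ to be
the task $(z_i,w_i,a_i)$ if $w_i\in S_y$, and the task $(z_i,z_y,a_i)$
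otherwise.

\begin{lemma}[Pieces]
\label{lem:piece}
If $S\ni z_i$ separates this piece with slack less than $L-3\eps$, then
$z_x\in S$ and $w_i,w_y\notin S$.
\end{lemma}

\begin{proof}
If $w_i\in S_y$, then $S$ is a shore of $e_i$ by definition. Otherwise
$z_y\notin S$, and part (c) of Lemma~\ref{lem:order}, applied to
$V\setminus S$, shows that $w_i\notin S$. So $S$ is again a shore of $e_i$. Part
(a) gives $z_x\in S$. Since $w_i\in S_y$ or $z_y\notin S$, part (b) gives
$w_y\notin S$.
\end{proof}

\subsection{Only the edges between two shores matter}

\begin{lemma}[Confinement]
\label{lem:conf}
In a chain, let $x<y$ and $K=\Gamma\cup H[S_y\setminus S_x]$. Let $z\in S_y$ and
$w\notin S_x$ be any vertices. Every set $S$ with $z,z_x\in S$ and
$w,w_y\notin S$ satisfies $d_K(S)\ge\lambda_{\Gamma^+}(z,w)-2\eps$.
\end{lemma}

\begin{proof}
The set $\tilde S=(S\cup S_x)\cap S_y$ separates $z$ and $w$. The sets
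$S\cap S_x$ and $S\cup S_y$ are shores of $e_x$ and $e_y$, respectively. Two
applications of submodularity give
\[
d_K(\tilde S)\le d_K(S)+\bigl(d_K(S_x)-a_x\bigr)+\bigl(d_K(S_y)-a_y\bigr).
\]
Since $S_x\subseteq\tilde S\subseteq S_y$, every edge of $\Gamma^+\setminus K$
that crosses $\tilde S$ crosses $S_x$ or $S_y$. Therefore
\[
d_{\Gamma^+}(\tilde S)\le d_K(S)+\bigl(d_{\Gamma^+}(S_x)-a_x\bigr)
+\bigl(d_{\Gamma^+}(S_y)-a_y\bigr)\le d_K(S)+2\eps.\qedhere
\]
\end{proof}

\section{Halving the Open Tasks}
\label{sec:round}

We now describe one round. It has a group-size parameter $R$ and uses
$q=\Theta(\ell)$, with a sufficiently large constant and $q\le R$. Write
$\nu=\E|N|/R$. Let $\phi$ be the expected number of open tasks of a fresh
batch at the start of the round.

\begin{lemma}[One round]
\label{lem:round}
A round preserves (I1)--(I3) and the guarding of open and parked tasks, with
margin $L-3\eps$. It never increases the number of open tasks of a fresh
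batch $B$, and their expected number afterwards is at most $\phi/2+O(\nu)$. It
increases $\E|U(B)|$ by $O(\ell\nu)$ and $\E[c(Y(B))]$ by $O(\ell^2)\,C/R$.
\end{lemma}

A round has two steps. The first ties most endpoints of open tasks to a small
set of vertices. The second keeps only a spanning forest on that set.

\subsection{Serving half of a sample}

The first step consumes $2R-1$ batches. Let $J$ consist of $R$ of them, and let
$T$ consist of the others together with $B$. Let $\Gamma$ be the union of the
bases of $J\cup T$. We add to $Z$ Jain's solution $H$ for the batches of $J$.
The base of $B$ is now $\Gamma^+=\Gamma\cup H$. The open tasks of $J\cup T$
satisfy the assumptions of Section~\ref{sec:chains}. In this step, all ends
are ends of open tasks.

\begin{lemma}[Most batches are cheap in every interval]
\label{lem:sample}
With probability at least $1-1/M$, the following holds for every chain of ends
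from $T$ and all $x<y$. For all but at most $q$ batches of $T$, some edge set
of cost at most $c(H[S_y\setminus S_x])$, added to $\Gamma$, makes all pieces of
that batch in $(x,y)$ done.
\end{lemma}

\begin{proof}
Condition on the earlier steps and on the multiset of records in $J\cup T$.
This fixes $\Gamma$, while $J$ remains a uniformly random half. A
\emph{certificate} consists of two ends $e'=(z',w',a')$ and
$e''=(z'',w'',a'')$ from $J\cup T$ and a vertex $v$. It \emph{encloses} an end
$(z,w,a)$ if
\begin{itemize}
\item $z$ lies in every shore of $e''$ with slack less than $\eps$ in
$\Gamma$; and
\item $w$ lies in no shore of $e'$ that avoids $v$ and has slack less than
$\eps$ in $\Gamma$.
\end{itemize}
The \emph{price} of a batch is the least cost of an edge set $X$ such that
$d_{\Gamma\cup X}(S)\ge a+\eps$ for each enclosed end $(z,w,a)$ of the batch
and each $S$ with $z,z'\in S$ and $w,w''\notin S$. It is infinite if there is no
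such $X$.

Prices do not depend on the choice of $J$. For one certificate, fix $q$
batches of highest price. The probability that none of them is in $J$ is at
most $2^{-q}$. There are $2^{O(\ell)}$ certificates. So with probability at
least $1-1/M$, every certificate has a batch of $J$ among its $q$ highest
prices. Assume this event.

Given a chain and $x<y$, use the certificate $e'=e_x$, $e''=e_y$, $v=z_{x+1}$.
Every enclosed end $(z,w,a)$ has $z\in S_y$ and $w\notin S_x$. If it belongs to
a batch of $J$, then $\lambda_{\Gamma^+}(z,w)\ge a+L$ by (I2). By
Lemma~\ref{lem:conf} and $L\ge3\eps$, every batch of $J$ has price at most
$c(H[S_y\setminus S_x])$. Hence all but at most $q$ batches of $T$ do too.

For $x<i<y$, the end $e_i$ is enclosed, by parts (a) and (b) of
Lemma~\ref{lem:order}. By Lemma~\ref{lem:piece}, every set containing $z_i$ that
separates its piece with slack less than $\eps$ is one of the sets $S$ in the
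definition of price. So the set $X$ attaining the price of a batch makes all
its pieces done.
\end{proof}

\subsection{Settling and parking}

The update of the first step is computed on $T$ as follows.
\begin{enumerate}
\item \emph{Mark} each end of $T$ independently with probability $1/16$. The
marks of the $R-1$ consumed batches are drawn once and reused for every fresh
batch. Then delete the open tasks that are done in $\Gamma^+$.
\item Call a remaining end of $T$ \emph{crowded} if it sees at least $64$
others. On the uncrowded ends, seeing is a directed graph of outdegree at
most $63$. Color them with $127$ colors so that no end sees another of its
color. Apply Lemma~\ref{lem:decomp} to each color.
\item In each chain, build a balanced binary tree whose leaves are the
intervals between consecutive marked ends. Each node is then an interval
$(x,y)$ with $e_x$ and $e_y$ marked. If at most $q$ ends lie strictly inside a
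leaf, they become \emph{pending}.
\item Process the internal nodes from the leaves up. At a node $(x,y)$,
consider each batch with pending ends inside it. Run Jain's algorithm, with
$\Gamma^+$ free, to make the pieces in $(x,y)$ of these ends done. The ends of
the $q$ batches with the most expensive solutions stay pending. The other
ends are \emph{settled}, with their pieces in $(x,y)$.
\item Ends that are still pending at the root $(x,y)$ are \emph{parked}, with
their pieces in $(x,y)$. Each batch with such an end adds $z_x$ and $w_y$ to
its set $U$.
\end{enumerate}
A chain with fewer than two marks is left alone.

Batch $B$ now runs Jain's algorithm once, with $\Gamma^+$ free, to make the
pieces of all its settled ends done. It adds the new edges to $Y(B)$. It lists
the pieces of its parked ends as parked tasks. Finally, it revises each open
task. If one of its ends was settled or parked with the whole task as its
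piece, the task is removed from the open list. Otherwise, each endpoint $z_i$
whose end was settled or parked with a piece $(z_i,z_y,a_i)$ is replaced by
$z_y$. A task whose endpoints coincide is deleted.

\paragraph{The invariants.}
An old task is done whenever its pieces and its revision are done, because
they form a path between its endpoints and have the same floor. This gives
(I3).

Call $v$ a \emph{relay} of an old task $(z,w,a)$ if no set $S$ with
$d_\Gamma(S)<a+L-3\eps$ contains $v$ but neither $z$ nor $w$. The endpoints are
relays, and so is each replacement vertex, by Lemma~\ref{lem:order}(c). A set
with $d_\Gamma(S)<a+L-3\eps$ that separates two relays must separate $z$ and
$w$. Otherwise the set or its complement would contradict the definition.
Hence every piece and every revised task inherits (I1), (I2), and guarding by
$N$, with margin $L-3\eps$. In particular, all calls to Jain's algorithm are
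feasible. By Lemma~\ref{lem:piece}, applied to a separating set or its
complement, $\{z_x,w_y\}$ guards each new parked task with this margin.

\paragraph{The number of guards.}
There are $O(|N|)$ chains, and at most $q$ batches park ends in each. By
averaging, $\E|U(B)|$ grows by $O(q\nu)$.

\paragraph{The cost.}
Each child passes up pending ends of at most $q$ batches, so at most $q$
batches settle ends at a node $(x,y)$. Assume the event of
Lemma~\ref{lem:sample}. At most $q$ of the solutions computed at the node cost
more than $2c(H[S_y\setminus S_x])$, and those batches stay pending.

In one chain, nodes of the same depth have disjoint sets $S_y\setminus S_x$.
The depth is $O(\ell)$, and a vertex lies in $O(1)$ regions. So the solutions
for settled ends cost $O(q\ell)\,c(H)=O(\ell^2)\,C$ in total. Each batch pays at
most twice its part of this total. Outside the event, a batch pays at most
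$2C$, by (I2). Averaging gives an expected increase of $O(\ell^2)\,C/R$.

\paragraph{Anchors.}
We give each endpoint $z$ of a remaining open task of floor $a$ an
\emph{anchor} $v$ with $\lambda_{\Gamma^+}(z,v)\ge a+\eps$. If possible, $v$ is
the vertex of a marked end of $T$. Otherwise $v=z$, and we call the endpoint
\emph{stray}. Marked ends and replaced endpoints are not stray. So a stray
endpoint comes from one of three kinds of ends:
\begin{itemize}
\item a crowded end that sees no marked end, which has probability at most
$(15/16)^{64}<1/50$;
\item an end in a run of more than $q$ unmarked ends of a chain, which has
probability at most $(q+1)(15/16)^{q+1}<1/50$;
\item an end with no mark before it, or no mark after it, in its chain. In
expectation there are $O(1)$ of these per chain.
\end{itemize}
Here we use that crowdedness and the chains do not depend on the marks. By
averaging, $B$ has at most $\phi/25+O(\nu)$ stray endpoints in expectation.

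\subsection{Keeping a spanning forest}

The second step consumes $R-1$ batches and adds Jain's solution for them to
$Z$. By (I2), all their tasks are now done in $Z$, and the connections to their
anchors also lie in $Z$.

Form a multigraph on the anchors of this group and $B$. It has one edge for
each open task, joining the anchors of its endpoints and weighted by its
floor. Compute a maximum-weight spanning forest. Batch $B$ keeps only those of
its open tasks that are in the forest.

The anchors of a deleted task of floor $a$ are joined by a path of forest
tasks with floors at least $a$. Each of these is either done in $Z$ or kept by
$B$. Once the kept tasks are done, consecutive anchors on the path have
connectivity at least $a+\eps$, so the deleted task is done too. This
preserves (I3).

The forest has no more edges than there are anchors. An anchor is of one of
three types: the vertex of a marked end of the $R-1$ consumed batches of $T$,
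the vertex of an end that one of the present $R$ batches marked in its own
update, or a stray endpoint. By averaging, the expected number of open tasks
kept by $B$ is at most
\[
\frac{2\phi}{16}+\frac{2\phi}{16}+\frac{\phi}{25}+O(\nu)\le\frac\phi2+O(\nu).
\]
This completes the proof of Lemma~\ref{lem:round}.

\section{Choosing the Parameters}
\label{sec:param}

We now finish the proof of Theorem~\ref{thm:loo}. The first layer has
$\Delta=m$, so its initial condition is trivial. Each layer replaces $\Delta$
by $\Delta-\eps=\Delta(1-1/(12\Pi\rho))$. After $O(\ell^3)$ layers we have
$\Delta<1$, and every request is served because connectivities are integers.

There are $O(\ell^4)$ hub steps and $O(\ell^5)$ rounds. For sufficiently large
constants $c_1$ and $c_2$, set
\[
R=\left\lfloor\frac{M}{c_1\ell^5}\right\rfloor,\qquad
r=\left\lfloor\frac{R}{c_2\ell^2}\right\rfloor .
\]
Then fewer than $M$ batches are consumed. If $r<2$, then $M=O(\ell^7)$, and
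the theorem holds with $Z=\varnothing$ and Jain's solution as $Y(B)$. So assume
$r\ge2$. Then $q\le R$, $R=\Omega(M/\ell^5)$, and $r=\Omega(M/\ell^7)$.

\paragraph{The end of a phase.}
Let $u=\E|U(B)|$ at the start of a phase, so that $\nu\le ru/R$. By
Lemma~\ref{lem:round} and~\eqref{eq:par}, the expected number of open tasks
after $\rho$ rounds is at most $n^22^{-\rho}+O(\nu)\le1/(8M)+O(\nu)$. Each batch
adds both endpoints of these tasks to $U(B)$, which then guards all its tasks.
By the choice of $c_2$, the new value of $u$ is at most
\[
O(\rho\ell\nu)+\frac1{4M}\le\frac u2+\frac1{4M}.
\]

\paragraph{The end of a layer.}
After $\Pi$ phases, $u\le n2^{-\Pi}+1/(2M)\le1/M$. If $U(B)$ is empty, no
separating set has slack less than $L$, so all tasks are done and (I3) applies.
Otherwise, the batch adds Jain's solution for $B$ to $Y(B)$. This happens with
probability at most $1/M$ and costs at most $2C$. In both cases the goal of the
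layer is met.

\paragraph{The total cost.}
By Lemmas~\ref{lem:hub} and~\ref{lem:round},
\[
\E[c(Y(B_M))]\le O(\ell^4)\frac{\ell^5C}{r}+O(\ell^5)\frac{\ell^2C}{R}
+O(\ell^3)\frac CM=O(\ell^{16})\frac CM .
\]
The set $Z$ consists of $O(\ell^5)$ solutions of cost at most $2C$ each, and
of the sets $Y$ of fewer than $M$ consumed batches. When a batch is consumed,
its set $Y$ has the same distribution as that of $B_M$ at that time. Hence
$\E[c(Z)]=O(\ell^{16})\,C$.

\paragraph{Running time.}
Each step updates at most $M$ records of polynomial size. An update makes
polynomially many calls to flow and cut routines and to Jain's algorithm. No
rule uses the value of $C$. The invariants hold on every execution and for
every batch, since exchangeability was used only to bound expectations. This
proves Theorem~\ref{thm:loo}.

\section{From Exchangeable Batches to Online Arrivals}

\subsection{Random order and two stages}

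\begin{proof}[Proof of Theorem~\ref{thm:random}]
Treat each request as a batch. For $M=1,2,4,\ldots$, when request $M$ arrives,
run \Prep{} on the first $M-1$ requests and buy $Z$. For each of the requests
$M,\ldots,2M-1$, buy the output of \Comp. Each of them, appended to the first
$M-1$ requests, gives an exchangeable sequence with $C\le\OPT$. So each value of
$M$ costs at most $2\alpha\,\OPT$ in expectation. There are at most
$1+\log_2h$ such values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $M=\lceil\sigma\rceil$. In the first stage, run \Prep{} on $M-1$ samples and
buy $Z$. In the second stage, run \Comp. Suppose that an optimal policy buys
$F_0$ and then $F_B$, with value $v=c(F_0)+\sigma\E[c(F_B)]$. Its purchases for
the samples and the real batch serve all $M$ batches, so
$\E[C]\le c(F_0)+M\E[c(F_B)]\le2v$. Our expected cost is at most
$\alpha(1+\sigma/M)\E[C]\le4\alpha v$.
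\end{proof}

\subsection{An arbitrary known distribution}

Consider a random request sequence of bounded length, with arbitrary
correlations, divided by position into $b$ consecutive blocks. Blocks after
the end of the sequence are empty. We first construct a growing fractional
solution. It is used only in the analysis.

\begin{lemma}
\label{lem:frac}
There are vectors $\xi_0\le\xi_1\le\cdots\le\xi_b$ such that $\xi_i$ is determined
by the first $i$ blocks and is feasible for their cut LP, and
$\E[c^\top\xi_b]\le2(1+\ln(2m))\,\E[\OPT]$.
\end{lemma}

\begin{proof}
Let $F^*$ be an optimal solution for the whole sequence. Let $\pi_i(e)$ be the
probability that $e\in F^*$ given the first $i$ blocks, and let
$\pi_i^*(e)=\max_{j\le i}\pi_j(e)$. Set $\xi_i(e)=\min\{1,2\pi^*_i(e)\}$ if
$\pi^*_i(e)\ge1/(2m)$, and $\xi_i(e)=0$ otherwise.

Consider a cut that separates a request of requirement $k$ in the first $i$
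blocks. Its $\pi_i$-mass is at least $k$. Suppose that $p$ of its edges have
$\pi_i(e)\ge1/2$. These have $\xi_i(e)=1$, so we may assume $p<k$. The edges with
$1/(2m)\le\pi_i(e)<1/2$ have $\pi_i$-mass at least $k-p-1/2\ge(k-p)/2$, and
$\xi_i\ge2\pi_i$ on them. So $\xi_i$ is feasible.

Each sequence $\pi_i(e)$ is a nonnegative martingale. By the maximal
inequality, $\Prb[\pi^*_b(e)\ge\theta]\le\pi_0(e)/\theta$. Therefore
\[
\E[\xi_b(e)]\le2\left(\pi_0(e)+\int_{1/(2m)}^1\frac{\pi_0(e)}\theta\,d\theta\right)
=2(1+\ln(2m))\,\pi_0(e).
\]
Finally, $c^\top\pi_0=\E[\OPT]$.
\end{proof}

\begin{lemma}
\label{lem:rec}
Let $\alpha$ be the factor of Theorem~\ref{thm:loo} for $M=b$, and let
$\beta=8\alpha(1+\ln(2m))$. For every cost function and every distribution on
sequences of at most $b^j$ requests, there is an online algorithm with expected
cost at most $\gamma_j\,\E[\OPT]$, where $\gamma_j=(j+1)\,b\,\beta^j$.
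\end{lemma}

\begin{proof}
For $j=0$, serve the only request optimally. For $j\ge1$, use $b$ blocks of
length at most $b^{j-1}$. Before block $i$, draw $b-1$ independent samples from
its distribution given the earlier blocks, and run \Prep{} on them. Buy the
resulting set $Z_i$ when the first request of the block arrives. Serve the
block by the algorithm for $j-1$, applied to this conditional distribution
with the edges of $Z_i$ free. This is valid because, given the earlier blocks,
block $i$ is independent of $Z_i$.

Let $C_i$ be the optimum for the union of the samples and the real block. Given
the earlier blocks, these $b$ batches are independent and identically
distributed. By Theorem~\ref{thm:loo} and induction, block $i$ has expected
cost at most $\alpha(1+\gamma_{j-1}/b)\,\E[C_i]$.

Each of the $b$ versions of the block determines a version of $\xi_i$, and all
of them dominate the same vector $\xi_{i-1}$. Their coordinatewise maximum is
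feasible for the cut LP of the union. By Jain's theorem,
\[
\E[C_i]\le2\,\E[c^\top\xi_{i-1}]+2b\,\E[c^\top(\xi_i-\xi_{i-1})].
\]
Summing over $i$ gives $\sum_i\E[C_i]\le4b\,\E[c^\top\xi_b]$. By
Lemma~\ref{lem:frac}, the total expected cost is at most
$\beta(b+\gamma_{j-1})\,\E[\OPT]\le\gamma_j\,\E[\OPT]$.
\end{proof}

\subsection{Oblivious arrivals}

\begin{proof}[Proof of Theorem~\ref{thm:adv}]
Repeated requests can be ignored, so sequences have length at most $h=n^2m$.
Let $j=\lceil\sqrt{\log m/\log\log m}\,\rceil$ and $b=\lceil h^{1/j}\rceil$. Then
$\beta=O(\log^{17}m)$, and $\gamma_j=2^{O(\sqrt{\log m\log\log m})}$.

For the given graph and costs, there are finitely many sequences and finitely
many deterministic online algorithms. Consider the zero-sum game between them
whose payoff is the cost of the algorithm minus $\gamma_j\,\OPT$. By
Lemma~\ref{lem:rec}, every distribution on sequences has a response of
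nonpositive expected payoff. By the minimax theorem, one distribution on
deterministic algorithms has nonpositive expected payoff on every sequence.
This is the required randomized algorithm.
\end{proof}

\section{The Remaining Polylogarithmic Question}

The loss in Theorem~\ref{thm:loo} is polylogarithmic, but Lemma~\ref{lem:rec}
pays it once per level of recursion. This is the only reason why
Theorem~\ref{thm:adv} is not polylogarithmic, and we do not know whether the
loss must compound. Our results do limit what a lower bound could look like.
It cannot be polynomial in $m$. If it is superpolylogarithmic, then by
Theorem~\ref{thm:random} it must depend on the order of the requests.

Efficiency is a separate question. The algorithm of Lemma~\ref{lem:rec} runs in
polynomial time when it can sample the future conditional on the past. The
minimax step removes the need for such a sampler, and we do not know how to
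carry it out efficiently.

\end{document}
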